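\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\pt}{\mathrm{pt}}
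\newcommand{\hq}{/\!\!/}

\title[Milnor's theorem and flat symplectic fibrations]{Milnor's splitting theorem, flat symplectic fibrations, and the homology of the symplectomorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the group of compactly supported symplectomorphisms of a connected symplectic manifold, or the Hamiltonian diffeomorphism group or the quantomorphism group of a closed one. We construct a discrete group $\Pi$ and a homomorphism $\Pi\to G$ such that $B\Pi\to BG$ induces an isomorphism on homology with all finite coefficients. In particular, in every dimension and every degree, a non-zero characteristic class of symplectic fibrations with finite coefficients remains non-zero on flat symplectic fibrations.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Mil}, Milnor studied the canonical map $\iota\colon BG^\delta\to BG$, where $G^\delta$ is a topological group $G$ made discrete. For a Lie group with finitely many components, he proved that $\iota$ is split surjective on homology with finite coefficients, and deduced that it is injective on integral cohomology. Thus no integral characteristic class is lost on passing to flat bundles, although Chern--Weil theory forces many real classes to vanish. His proof rests on maximal compact subgroups and maximal tori.

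In this paper, we prove the splitting theorem for the transformation groups of symplectic geometry, whose homotopy types are almost always unknown. Let $(X,\omega)$ be a connected symplectic manifold without boundary, of dimension $2n\geq 2$. Let $G$ be one of the following groups, with its Lie group topology:
\begin{enumerate}[(a)]
\item the group $\Symp_c(X,\omega)$ of compactly supported symplectomorphisms;
\item the Hamiltonian diffeomorphism group $\Ham(X,\omega)$, where $X$ is closed;
\item the quantomorphism group $Q$ of a prequantization $S^1$-bundle over $X$, where $X$ is closed and integral.
\end{enumerate}

\begin{theorem}\label{thm:main}
There exist a discrete group $\Pi$ and a homomorphism $\rho\colon\Pi\to G$ such that the homotopy fiber of the composite
\[
B\Pi\xrightarrow{B\rho}BG^\delta\xrightarrow{\ \iota\ }BG
\]
has the $\FF_p$-homology of a point for every prime $p$. In particular, this composite induces isomorphisms on homology and cohomology with coefficients in any local system of finite abelian groups on $BG$.
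\end{theorem}

As far as finite coefficients can tell, the universal symplectic fibration may therefore be replaced by a flat one. This gives the symplectic form of Milnor's theorem.

\begin{corollary}\label{cor:milnor}
For every $m\geq 2$, the map $\iota_*\colon H_*(BG^\delta;\ZZ/m)\to H_*(BG;\ZZ/m)$ is split surjective, and the ring homomorphism $\iota^*\colon H^*(BG;\ZZ/m)\to H^*(BG^\delta;\ZZ/m)$ is split injective. Every element of the kernel of
\[
\iota^*\colon H^k(BG;\ZZ)\to H^k(BG^\delta;\ZZ)
\]
is divisible by all positive integers. This kernel is zero if $H_{k-1}(BG;\ZZ)$ is finitely generated.
\end{corollary}

For example, the symplectomorphism group of a closed surface of genus at least two is homotopy equivalent to the mapping class group. Hence the integral cohomology of the mapping class group injects, in all degrees, into the cohomology of the discrete group of area-preserving diffeomorphisms. Theorem \ref{thm:main} also produces flat fibrations.

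\begin{corollary}\label{cor:bordism}
Let $B$ be a closed oriented manifold. If the class of a $G$-bundle over $B$ has finite order in the oriented bordism group of $BG$, then the bundle is bordant to a flat $G$-bundle.
\end{corollary}

These statements fail over $\RR$. For instance, Reznikov's classes \cite{Rez} vanish on flat fibrations. The next corollary shows that a class which is lost in this way reappears as torsion one degree lower.

\begin{corollary}\label{cor:torsion}
Suppose that $u_1,\dots,u_r\in H^k(BG;\ZZ)$ are linearly independent in $H^k(BG;\RR)$ and become zero in $H^k(BG^\delta;\RR)$. Then $H_{k-1}(BG^\delta;\ZZ)$ has a direct summand isomorphic to $(\QQ/\ZZ)^r$.
\end{corollary}

Let us compare these results with earlier ones. Maruyama \cite{Mar} represented the Dixmier--Douady class $D^\delta=\iota^*D$ of flat symplectic fibrations by an explicit group three-cocycle. He showed that it is non-zero for $\mathbb{C}P^n$ by applying Milnor's theorem to $PU(n+1)$. Nosaka \cite{Nos} used actions of $SU(2)$ to find $\QQ/\ZZ$ in the third homology of the discrete symplectomorphism groups of $\mathbb{C}P^1$, $\mathbb{C}P^1\times\mathbb{C}P^1$, and $\mathbb{C}P^2$. Such arguments apply only to classes detected by a finite-dimensional Lie group, and our results need no such group. By Corollary \ref{cor:milnor}, the classes $D$ and $D^\delta$ have the same order for every closed, one-connected, and integral $X$ for which $H_2(B\Symp(X,\omega);\ZZ)$ is finitely generated. By Corollary \ref{cor:torsion}, the group $\QQ/\ZZ$ occurs in the degrees $3,5,\dots,2n-1$ for small rational blow-ups of any closed, one-connected, and integral $X$ (Theorem \ref{thm:example}).

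For surfaces, the stable characteristic classes of flat symplectic fibrations were studied by Kotschick and Morita \cite{KM} and by Nariman \cite{Nar20}. Nariman also proved Milnor's injectivity for diffeomorphism groups of surfaces in a stable range \cite{Nar17}, and asked for a general statement of this kind for diffeomorphism groups \cite{Nar18}.

The proof of Theorem \ref{thm:main} has two parts. First, we identify the homotopy fiber of $\iota$, equivariantly and modulo $p$, with a space of sections over $X$. This is a statement of Mather--Thurston type \cite{Thu}, which for surfaces goes back to McDuff \cite{McD}. Our argument uses Thurston's fragmentation (see \cite{Nar23}), corrected by Moser's method, together with homology fibrations as in \cite{MS,Seg}. The classical proofs shrink open sets by embeddings, which is impossible symplectically. We use translations and an excision property instead. Second, we show that the space of sections has a homotopy fixed point. This is deduced from the decomposition of $BU(n)$ due to Jackowski, McClure, and Oliver \cite{JMO}. The idea of obtaining a splitting from a fixed point in an equivariant Mather--Thurston theorem was used for the circle in \cite{Nar18}.

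We do not decide whether $\iota$ itself is an isomorphism with finite coefficients. For Lie groups, that is Milnor's isomorphism conjecture.

The paper is arranged as follows. Section \ref{sec:prelim} collects the homotopy theory that we use. In Section \ref{sec:connections}, we study flat Hamiltonian connections with compact support. In Section \ref{sec:scanning}, we compare them with spaces of sections. Section \ref{sec:proof} contains the proofs of Theorem \ref{thm:main} and its corollaries, and Section \ref{sec:example} treats blow-ups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Completion}
Spaces are simplicial sets, and $S\hq H$ denotes the Borel construction of an action of a simplicial group $H$ on $S$. The letter $p$ denotes an arbitrary prime, and homology has coefficients in $\FF_p$ unless others are shown. A \textit{$p$-equivalence} is a map inducing an isomorphism on this homology. We write $S\to S^\wedge_p$ for the Bousfield--Kan completion. The space $S^\wedge_p$ is a Kan complex, and it inherits any action of a simplicial group on $S$.

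\begin{theorem}[{\cite[I.5.5, I.6.1, II.5.1, VI.5]{BK}}]\label{thm:BK}
The completion has the following properties.
\begin{enumerate}
\item A map is a $p$-equivalence if and only if its completion is a weak equivalence.
\item If $\widetilde H_i(S)=0$ for $i\leq k$, then $S^\wedge_p$ is $k$-connected.
\item Completion preserves fiber sequences with connected fiber and simply connected base.
\item If $S$ is simply connected, then $S\to S^\wedge_p$ is a $p$-equivalence, and the homotopy groups of $S^\wedge_p$ are modules over the $p$-adic integers.
\end{enumerate}
\end{theorem}

We often use the fact that $\widetilde H_*(K(V,1))=0$ for a $\QQ$-vector space $V$.

\begin{lemma}\label{lem:JMO}
There is a map $T_p\to BU(n)^\delta$ whose composite with $\iota\colon BU(n)^\delta\to BU(n)$ is a $p$-equivalence.
\end{lemma}

\begin{proof}
Put $H=U(n)$. By \cite[Theorem 1.4 and Proposition 1.6]{JMO}, there is a finite category $\mathcal R$ of orbits $H/P$ and $H$-maps, with each $P$ an extension of a finite $p$-group by a torus, such that
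\[
\hocolim_{\mathcal R}\,EH\times_H(H/P)\to BH
\]
is a $p$-equivalence. Since $\mathcal R$ is discrete, we can forget the topology of each orbit and set
\[
T_p=\hocolim_{\mathcal R}\,EH^\delta\times_{H^\delta}(H/P)^\delta .
\]
The map between the two diagrams consists of the maps $BP^\delta\to BP$. Their homotopy fibers have the form $K(\RR^r,1)$, so they are $p$-equivalences.
\end{proof}

\subsection{Presheaves on manifolds}
Let $\Delta^k=\{t\in\RR^{k+1}\mid\sum t_i=1\}$ be the extended simplex. For a presheaf $\cE$ of sets on the category of smooth manifolds, let $|\cE|$ be the simplicial set $k\mapsto\cE(\Delta^k)$. For a presheaf of simplicial sets we take the diagonal. A manifold $P$ represents a presheaf, and $|P|$ has the homotopy type of $P$. The \textit{stalks} of $\cE$ are the colimits of $\cE(W)$ over the open balls $W$ about $0\in\RR^k$, for $k\geq0$. Their elements are called \textit{germs}.

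\begin{theorem}\label{thm:stalk}
If $\cE\to\cE'$ is a weak equivalence on all stalks, then $|\cE|\to|\cE'|$ is a weak equivalence. The same holds for $p$-equivalences.
\end{theorem}

Indeed, $|\cdot|$ takes \v{C}ech local equivalences to weak equivalences \cite{Bun,Pav}, and on manifolds these coincide with the stalkwise equivalences (see \cite{GM}). The second statement is the first one applied to the free $\FF_p$-modules on $\cE$ and $\cE'$. From now on, a map of presheaves is called a weak equivalence or a $p$-equivalence if it becomes one after applying $|\cdot|$.

\begin{lemma}\label{lem:union}
Let $(\cE_i)_{i\in I}$ be an increasing family of subpresheaves of $\cE$, indexed by a poset. Suppose that, for each germ of $\cE$, the set of $i$ for which it is a germ of $\cE_i$ is non-empty and downward directed. Then $\hocolim_I|\cE_i|\to|\cE|$ is a weak equivalence.
\end{lemma}

\begin{proof}
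The fiber of $\hocolim_I\cE_i\to\cE$ over a germ is the nerve of a non-empty directed poset, which is contractible. Apply Theorem \ref{thm:stalk}.
\end{proof}

\begin{lemma}\label{lem:concordance}
Let $\cE'\subset\cE$ be sheaves such that $\cE'(\pt)=\cE(\pt)$ is a point. Suppose that every $a\in\cE(\RR^k)$ which lies in $\cE'$ outside a compact set is concordant to an element of $\cE'(\RR^k)$, by a concordance in $\cE(\RR^k\times\RR)$ which is constant outside a compact subset of $\RR^k$. Then $\cE'\to\cE$ is a weak equivalence.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.17]{MW}, the group $\pi_k|\cE|$ consists of the elements of $\cE(S^k)$ which are trivial near the base point, modulo concordances with the same property. The hypothesis for $\RR^k=S^k\setminus\pt$ gives surjectivity on $\pi_k$. A null-concordance in $\cE$ of an element of $\cE'$ lies in $\cE'$ outside a compact subset of $\RR^k\times\RR$. The hypothesis for $\RR^{k+1}$ therefore gives injectivity.
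\end{proof}

For a map $r\colon\cE\to\cB$ and $a\in\cB(\RR^k)$, put $\cE_a=\RR^k\times_{\cB}\cE$. Let $\cE_{a,t}$ be the fiber of $\cE_a$ over $t\in\RR^k$.

\begin{lemma}\label{lem:theoremB}
Suppose that $\cB(\pt)=\{0\}$ and that $\cE_{a,t}\to\cE_a$ is a $p$-equivalence for all $k$, $a$, and $t$. Then the map from $|r^{-1}(0)|$ to the homotopy fiber of $|r|$ is a $p$-equivalence.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the category of pairs $(\RR^k,a)$ and smooth maps over $\cB$. On each $\RR^l$, the maps $\hocolim_{\mathcal C}\RR^k\to\cB$ and $\hocolim_{\mathcal C}\cE_a\to\cE$ are weak equivalences, because their fibers are nerves of categories with an initial object. Thus $|r|$ is equivalent to the projection $\hocolim_{\mathcal C}|\cE_a|\to B\mathcal C$. By the hypothesis, every morphism of $\mathcal C$ induces a $p$-equivalence between the spaces $|\cE_a|$. The lemma follows from the homological form of Quillen's Theorem B (\cite{MS}; see also \cite[Section IV.5]{GJ}).
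\end{proof}

Let $\Lambda$ be the simplicial abelian group whose $k$-simplices are the closed one-forms on $\Delta^k$. It is the quotient of the contractible group $|\RR|$ by the constants. Hence it is a $K(\RR,1)$, and $\widetilde H_*(\Lambda)=0$.

\section{Flat Hamiltonian connections}\label{sec:connections}

\subsection{The definition and Moser's method}
Let $(U,\omega)$ be a symplectic manifold of dimension $2n$, and let $P$ be a manifold. The pullback of $\omega$ to $P\times U$ is again denoted by $\omega$. A one-form on $P\times U$ is \textit{horizontal} if it restricts to zero on every fiber $\{t\}\times U$.

\begin{definition}
A \textit{flat Hamiltonian connection} on $P\times U$ is a horizontal one-form $A$ satisfying $(\omega+dA)^{n+1}=0$.
\end{definition}

The kernel of $\omega+dA$ is then a foliation complementary to the fibers. Its parallel transport along a path $\gamma$ in $P$ is generated, up to sign, by the Hamiltonian $A(\dot\gamma)$.

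For fixed $P$, the flat Hamiltonian connections form a sheaf on $U$ with base point $0$. For a locally closed subset $K\subset U$, let $\cF(K)(P)$ be the set of compactly supported sections of this sheaf over $K$. Such a section is represented by a connection on $P\times O$, where $O$ is a neighborhood of $K$. If $K$ is open, it is simply a connection supported in $P\times L$ for a compact set $L\subset K$. The presheaf $\cF(K)$ depends only on a neighborhood of $K$. It is covariant for open inclusions and contravariant for closed inclusions, and it takes finite disjoint unions to products. The space $|\cF(K)|$ has one vertex, so it is connected.

Let $\alpha$ be any one-form on $P\times U$ whose support is proper over $P$. Assume that $(\omega+d\alpha)^{n+1}=0$ and that $\omega_s=\omega+s\,d\alpha$ is non-degenerate on the fibers for $0\leq s\leq1$. There is a unique vector field $\xi_s$ tangent to the fibers such that $\gamma_s=\alpha+i_{\xi_s}\omega_s$ is horizontal. Let $\Psi_s$ be its flow, and set
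\[
M(\alpha)=\int_0^1\Psi_s^*\gamma_s\,ds .
\]
This construction commutes with pullback in $P$.

\begin{lemma}\label{lem:moser}
The form $M(\alpha)$ is a flat Hamiltonian connection supported in $\supp\alpha$. It equals $\alpha$ on every open set on which $\alpha$ is horizontal. Moreover, $\gamma_s$ vanishes on every open set on which $\alpha$ is locally pulled back from $U$.
\end{lemma}

\begin{proof}
The form $M(\alpha)$ is horizontal because $\Psi_s$ preserves the fibers. Cartan's formula gives $\frac{d}{ds}\Psi_s^*\omega_s=d\Psi_s^*\gamma_s$. Hence $\omega+dM(\alpha)=\Psi_1^*(\omega+d\alpha)$, which proves flatness. On an open set where $\alpha$ is horizontal, we have $\xi_s=0$, $\Psi_s=\mathrm{id}$, and $\gamma_s=\alpha$. This applies in particular to the complement of $\supp\alpha$. Where $\alpha$ is locally pulled back from $U$, so is $\gamma_s$, and a horizontal form of this kind is zero.
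\end{proof}

\subsection{Fragmentation and excision}

\begin{proposition}\label{prop:fragmentation}
Let $(V_i)$ be a family of open subsets of $U$ such that every finite subset of $U$ lies in some $V_i$. Then $\bigcup_i\cF(V_i)\to\cF(U)$ is a weak equivalence.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:stalk}, we may pass to the associated sheaves $\cE'\subset\cE$. We verify the hypothesis of Lemma \ref{lem:concordance}. Let $A=\sum A_j\,dt_j\in\cE(\RR^k)$ lie in $\cE'$ outside a compact set $C$. Take a compactly supported function $\beta\colon\RR^k\to[0,1]$ equal to $1$ near $C$. Take a compact set $L\subset U$ which contains the support of $A$ over the $1$-neighborhood of $\supp\beta$. Distances in $\RR^k$ are measured in the maximum norm.

Fix a complete Riemannian metric on $U$. Since $L^k$ is compact, there is $\delta>0$ such that the $3\delta$-neighborhood of any $k$ points of $L$ lies in some $V_i$. We choose the following smooth functions:
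\begin{itemize}
\item non-negative functions $\mu_1,\dots,\mu_N$ on $U$, each supported in a $\delta$-ball centered in $L$, whose sum is at most $1$ and equals $1$ near $L$;
\item functions $\varphi_1,\dots,\varphi_N\colon\RR\to\RR$ with $|\varphi_l(r)-r|\leq1$, whose derivatives have pairwise disjoint supports;
\item a function $\lambda\colon\RR\to[0,1]$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.
\end{itemize}
For the $\varphi_l$ one can take smoothed staircase functions with steps at different places. For $0<\varepsilon<1$, define $u\colon\RR^k\times\RR\times U\to\RR^k$ by
\[
u_j(t,\tau,x)=t_j+\lambda(\tau)\beta(t)\sum_l\mu_l(x)\bigl(\varepsilon\varphi_l(t_j/\varepsilon)-t_j\bigr).
\]
Then $|u-t|\leq\varepsilon$. Let $\alpha$ be the pullback of $A$ under $(t,\tau,x)\mapsto(u,x)$. This map preserves $\omega$, so $(\omega+d\alpha)^{n+1}=0$. The restriction of $\alpha$ to a fiber is $\sum_jA_j(u,x)\,d_xu_j$, which is $O(\varepsilon)$ in the $C^1$-norm, uniformly in $(t,\tau)$. For small $\varepsilon$, the connection $M(\alpha)$ is therefore defined, and the flow $\Psi_s$ moves points by less than $\delta$. By Lemma \ref{lem:moser}, $M(\alpha)$ is a concordance from $A$ to a connection $A'$, and it is constant outside $\supp\beta$.

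It remains to show that $A'$ lies in $\cE'$ near each $t^0\in\RR^k$. This is clear if $t^0\notin\supp\beta$.

Suppose that $t^0$ lies in the compact set $\supp\beta\cap\supp(1-\beta)$, which is disjoint from $C$. If $\varepsilon$ is small enough, independently of $t^0$, then the restriction of $A$ to the $2\varepsilon$-neighborhood of $t^0$ belongs to some $\cF(V_i)$. Since $\supp M(\alpha)\subset\supp\alpha$, the restriction of $A'$ to the $\varepsilon$-neighborhood belongs to the same $\cF(V_i)$.

In the remaining case, $\beta=1$ near $t^0$. On a small neighborhood $W$ of $t^0$, there is for each $j$ an index $l(j)$ such that $\varphi_l(t_j/\varepsilon)$ is constant for all $l\neq l(j)$. Put $S=\bigcup_{j=1}^k\supp\mu_{l(j)}$. For $t\in W$, $\tau=1$, and $x$ near $L$, we have
\[
u_j=\varepsilon\sum_l\mu_l(x)\varphi_l(t_j/\varepsilon),
\]
which is independent of $t$ if $x\notin S$. For $x\notin L$, the form $\alpha$ vanishes. Hence, at $\tau=1$, the form $\alpha$ is locally pulled back from $U$ on $W\times(U\setminus S)$, and $\gamma_s=0$ there. It follows that $A'|_W$ is supported in the closed $\delta$-neighborhood of $S$, which lies in some $V_i$.
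\end{proof}

We say that a closed subset $C\subset U$ is \textit{negligible in $U$} if $\cF(U\setminus C)\to\cF(U)$ is a $p$-equivalence.

\begin{proposition}\label{prop:excision}
Let $C$ be closed in $U$, and let $O$ be an open neighborhood of $C$. Then $C$ is negligible in $U$ if and only if it is negligible in $O$.
\end{proposition}

\begin{proof}
Choose a continuous function $f\colon U\to[0,1]$ equal to $0$ on $C$ and to $1$ outside $O$. Put $U_r=\{f<r\}$ for $0<r<1$. For an open set $V\supset C$, write
\[
R_*(V)=H_*(|\cF(V)|,|\cF(V\setminus C)|).
\]
Fix $r$ and an open set $V\supset U_r$. Let $S$ range over the non-empty finite subsets of $(0,r)$, ordered by reverse inclusion. The sets $V\setminus f^{-1}(S)$ are closed under intersection, and every finite subset of $V$ lies in one of them. The same is true after removing $C$. Proposition \ref{prop:fragmentation} and Lemma \ref{lem:union} express both $|\cF(V)|$ and $|\cF(V\setminus C)|$ as homotopy colimits over $S$. We obtain a first quadrant spectral sequence which converges to $R_*(V)$ and whose second page consists of the derived colimits of $S\mapsto R_*(V\setminus f^{-1}(S))$.

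The set $V\setminus f^{-1}(S)$ is the disjoint union of $U_{\min S}$ and an open set $V_S$ which does not meet $C$. By the K\"unneth formula,
\[
R_*(V\setminus f^{-1}(S))\cong R_*(U_{\min S})\otimes H_*(|\cF(V_S)|).
\]
If $R_*(U_s)=0$ for all $s$, we conclude that $R_*(U)=R_*(O)=0$. Otherwise, let $d$ be the least degree in which some $R_d(U_s)$ is non-zero, and take $r$ with $R_d(U_r)\neq0$. Since $|\cF(V_S)|$ is connected, the spectral sequence gives
\[
R_d(V)\cong\colim_S R_d(U_{\min S}).
\]
The right-hand side is independent of $V$. Taking $V=U_r$, $O$, and $U$, we see that $R_d(O)$ and $R_d(U)$ are both non-zero.
\end{proof}

\begin{lemma}\label{lem:translation}
Let $v\in\RR^{2n}$, and let $V\subset\RR^{2n}$ be an open set with $V+sv\subset V$ for all $s\geq0$.
\begin{enumerate}
\item On every finite subcomplex of $|\cF(V)|$, translation by a positive multiple of $v$ is homotopic to the inclusion.
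\item Let $V'\subset V$ be open with $V'+sv\subset V'$ for all $s\geq0$. If every compact subset of $V$ is moved into $V'$ by some positive multiple of $v$, then $\cF(V')\to\cF(V)$ is a $p$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite subcomplex involves only connections supported in one compact set $L\subset V$. By cutting off a linear function, we get a compactly supported Hamiltonian $h$ on $V$ whose flow $g_s$ is such that $g_1$ is the given translation near $L$. The map $\Psi(s,x)=(s,g_s^{-1}(x))$ satisfies $\Psi^*\omega=\omega+dB$ with $B=\pm h\,ds$. For $\sigma\colon P\to\RR$, let $\Psi_\sigma$ be the induced diffeomorphism of $P\times V$. Then
\[
(\sigma,A)\mapsto\Psi_\sigma^*A+\sigma^*B
\]
defines a map $\RR\times\cF(V)\to\cF(V)$, which gives the homotopy in (1).

By (1), a cycle in $|\cF(V)|$ is homologous to a translate lying in $|\cF(V')|$. If a cycle in $|\cF(V')|$ bounds in $|\cF(V)|$, then a translate of it bounds in $|\cF(V')|$. By (1) for $V'$, so does the cycle itself. This proves (2).
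\end{proof}

\begin{lemma}\label{lem:collapse}
Let $C$ be a closed subset of $U$ which lies in a Darboux chart and has the form $L\times(0,c]$ there. Here $L\subset\RR^{2n-1}$ is compact, and the last factor refers to any one of the coordinates or its negative. Then $C$ is negligible in $U$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:translation}(2), the set $C$ is negligible in the half-space $\RR^{2n-1}\times(0,\infty)$. It has an open neighborhood contained in both this half-space and the chart. Apply Proposition \ref{prop:excision} twice.
\end{proof}

\subsection{The restriction map}
A \textit{plaque} of dimension $j$ is a subset $K$ of a Darboux chart which is open in a translate of a $j$-dimensional coordinate subspace. After translating and reordering the coordinates, we write them as $(y,z)\in\RR^j\times\RR^{2n-j}$ with $K\subset\{z=0\}$.

\begin{proposition}\label{prop:restriction}
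Let $K$ be a plaque of dimension $j<2n$ which is closed in $U$. Then the map from $|\cF(U\setminus K)|$ to the homotopy fiber of the restriction $|\cF(U)|\to|\cF(K)|$ is a $p$-equivalence. Moreover, $|\cF(K)|$ is simply connected.
\end{proposition}

\begin{proof}
By a \textit{box} we mean a subset $N=L\times[-c,c]^{2n-j}$ of the chart, where $L\subset K$ is compact and $c>0$. For every box, the map
\begin{equation}\label{eq:box}
\cF(U\setminus(K\cup N))\to\cF(U\setminus K)
\end{equation}
is a $p$-equivalence. Indeed, we can remove the sets
\[
L\times[-c,c]^{i-1}\times(\pm(0,c])\times\{0\},\qquad i=1,\dots,2n-j,
\]
from $U\setminus K$ one after another. Each is closed in what remains, so Lemma \ref{lem:collapse} applies to it.

Let $\cB\subset\cF(K)$ consist of the restrictions of connections supported in a box. We first show that $\cB$ has the same stalks as $\cF(K)$. Represent a germ at $0\in\RR^k$ by a connection $A=\sum A_i\,dt_i$ on $W\times O$, where $W$ is a ball and $O\supset K$. Let $L$ be a compact neighborhood in $K$ of its support. For small $c$, the box $N$ lies in $O$, and $A$ vanishes near $W\times\partial L\times[-c,c]^{2n-j}$. Take a function $\chi(z)\in[0,1]$ which is supported in $(-c,c)^{2n-j}$ and equals $1$ near $0$. Let $\alpha$ be the pullback of $A|_{W\times N}$ under
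\[
(t,y,z)\mapsto(\chi(z)t,y,z),
\]
extended by zero to $W\times U$. Then $(\omega+d\alpha)^{n+1}=0$. The restriction of $\alpha$ to the fiber over $t$ is $\sum_i t_iA_i(\chi t,y,z)\,d\chi$, which is $O(|t|)$ in the $C^1$-norm. After shrinking $W$, the connection $M(\alpha)$ is defined. By Lemma \ref{lem:moser}, it is supported in $N$ and agrees with $A$ near $K$, as required.

By Theorem \ref{thm:stalk}, we may replace $\cF(K)$ by $\cB$, and $\cF(U)$ by the preimage $\cE$ of $\cB$. We now verify the hypothesis of Lemma \ref{lem:theoremB}. Let $a\in\cB(\RR^k)$ be the restriction of a connection $\widetilde A$ supported in a box $N$. Parallel transport from the origin gives symplectomorphisms $g_t$ supported in $N$ such that $\Psi(t,x)=(t,g_t(x))$ satisfies $\Psi^*(\omega+d\widetilde A)=\omega$. Put
\[
U_t=g_t^{-1}(U\setminus K),\qquad V_0=U\setminus(K\cup N).
\]
Since $g_t$ is the identity on $V_0$, it identifies the map $\cF(V_0)\to\cF(U_t)$ with \eqref{eq:box}. Thus this map is a $p$-equivalence for every $t$.

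An element of $\cE_a(P)$ is a pair $(\sigma,A')$, where $\sigma\colon P\to\RR^k$ and $A'\in\cF(U)(P)$ agrees with $\sigma^*\widetilde A$ near $K$. Set $B=\Psi_\sigma^*(A'-\sigma^*\widetilde A)$. This connection is flat, because $\omega+dB=\Psi_\sigma^*(\omega+dA')$. The assignment $(\sigma,A')\mapsto(\sigma,B)$ identifies the stalks of $\cE_a$ with those of the presheaf
\[
\mathcal D(P)=\{(\sigma,B)\in(\RR^k\times\cF(U))(P)\mid x\in U_{\sigma(q)}\text{ for all }(q,x)\in\supp B\},
\]
and it identifies $\cE_{a,t}$ with $\cF(U_t)$.

Let $I$ be the poset of pairs $(W,V)$ of open sets in $\RR^k$ and $U$ such that $V\subset U_t$ for all $t\in W$. It is closed under intersection. Since supports are compact, each germ of $\mathcal D$ lies in $W\times\cF(V)$ for some $(W,V)\in I$. By Lemma \ref{lem:union}, we have $|\mathcal T|\simeq|\mathcal D|$ for the simplicial presheaf
\[
\mathcal T=\hocolim_{(W,V)\in I}W\times|\cF(V)|,
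\]
in which $|\cF(V)|$ is regarded as a constant presheaf. The part of a stalk of $\mathcal T$ lying over a germ $\sigma$ with $\sigma(0)=t$ is
\[
\hocolim_{(W,V)\in I,\ t\in W}|\cF(V)|\simeq|\cF(U_t)|,
\]
again by Lemma \ref{lem:union}. Therefore the map $\RR^k\times|\cF(V_0)|\to\mathcal T$ given by $(\RR^k,V_0)\in I$ is a $p$-equivalence on stalks. By Theorem \ref{thm:stalk}, the inclusion $\RR^k\times\cF(V_0)\to\mathcal D$ is a $p$-equivalence. Since $\cF(V_0)\to\cF(U_t)$ is also one, so is $\cF(U_t)\to\mathcal D$. Lemma \ref{lem:theoremB} now gives the first assertion.

In particular, the homotopy fiber is connected, so $\pi_1|\cF(U)|\to\pi_1|\cF(K)|$ is surjective. We apply this with $U=K\times\RR^{2n-j}$. By Lemma \ref{lem:translation}(1) in a $z$-direction, every loop in $|\cF(U)|$ is freely homotopic to a loop in $|\cF(U\setminus K)|$. Hence $\pi_1|\cF(K)|$ is trivial.
\end{proof}

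\begin{remark}\label{rem:top}
If a plaque $K$ of dimension $2n$ is closed in $U$, then $\cF(U)=\cF(U\setminus K)\times\cF(K)$, and the restriction is a product projection.
\end{remark}

\begin{proposition}\label{prop:connectivity}
For the origin $0\in\RR^{2n}$, we have $\widetilde H_i(|\cF(\{0\})|)=0$ for $i\leq2n+1$.
\end{proposition}

\begin{proof}
Put $K_j=(0,\infty)^j\times\{0\}\subset\RR^{2n}$. Let $d_j\leq\infty$ be the least degree in which $\widetilde H_*(|\cF(K_j)|)$ is non-zero. For $1\leq j\leq2n$, consider the open sets
\[
O=(0,\infty)^{j-1}\times\RR^{2n-j+1},\qquad O'=O\setminus K_{j-1},\qquad O''=O'\setminus K_j.
\]
Lemma \ref{lem:translation}(2), in the negative $j$-th coordinate direction, shows that $\cF(O'')\to\cF(O)$ is a $p$-equivalence. Thus
\[
H_{i+1}(|\cF(O)|,|\cF(O')|)\cong H_i(|\cF(O')|,|\cF(O'')|).
\]
By Proposition \ref{prop:restriction}, Remark \ref{rem:top}, and the Serre spectral sequence, the homology of the first pair begins in degree $d_{j-1}$, and that of the second pair begins in degree $d_j$. Hence $d_{j-1}=d_j+1$, and $d_0=d_{2n}+2n$.

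The set $K_{2n}$ is open and diffeomorphic to $\RR^{2n}$. Let $H$ be its group of compactly supported Hamiltonian diffeomorphisms. Parallel transport identifies $|\cF(K_{2n})|$ with $|H|/H^\delta$, whose fundamental group is the universal cover $\widetilde H$. By Banyaga's theorem \cite{Ban}, the Calabi homomorphism identifies the abelianization of $\widetilde H$ with $\RR$. Since $\RR\otimes\FF_p=0$, we get $d_{2n}\geq2$.
\end{proof}

\section{The scanning map}\label{sec:scanning}

\subsection{The space of germs}
A \textit{flat symplectic connection} on $P\times U$ is a closed two-form $\Omega$ which restricts to $\omega$ on the fibers and satisfies $\Omega^{n+1}=0$. Such forms can be pulled back by arbitrary smooth families of symplectic embeddings. We define three presheaves, each consisting of germs along $P\times\{0\}\subset P\times\RR^{2n}$:
\begin{itemize}
\item $Y(P)$ consists of the germs of flat symplectic connections;
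\item $\Fr(U)(P)$ consists of the germs of smooth families of symplectic embeddings into $U$;
\item $J(P)\subset\Fr(\RR^{2n})(P)$ is the group of those families which fix the origin.
\end{itemize}
The simplicial group $|J|$ acts on $|Y|$ and on $|\Fr(U)|$. By Darboux's theorem with parameters, evaluation at the origin makes $|\Fr(U)|\to|U|$ a principal $|J|$-bundle. The deformation $\phi(sx)/s$ retracts $J$ onto the linear symplectic group. Hence $|U(n)|\to|J|$ is a weak equivalence, and $B|J|\simeq BU(n)$ is simply connected.

\begin{proposition}\label{prop:fixed}
There is a $(2n+1)$-connected Kan complex $\hY$ with an action of $|J|$, together with an equivariant map $|Y|\to\hY$, such that:
\begin{enumerate}
\item the composite $|\cF(\{0\})|\to|Y|\to\hY$, where the first map is $A\mapsto\omega+dA$, is a $p$-equivalence for every prime $p$;
\item the action of $|J|$ on $\hY$ has a fixed vertex.
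\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y'(P)$ be the set of germs of flat Hamiltonian connections along $P\times\{0\}$. It has the same stalks as $\cF(\{0\})$. Every $\Omega\in Y(\Delta^k)$ is of the form $\omega+dA$ with $A$ horizontal. To find $A$, apply the radial homotopy operator in the fibers to $\Omega-\omega$, and add a primitive of $\Omega|_{\Delta^k\times\{0\}}$. The form $A$ is unique up to a closed one-form on $\Delta^k$. Thus $|Y'|\to|Y|$ is a principal $\Lambda$-bundle, and hence a $p$-equivalence. By Propositions \ref{prop:restriction} and \ref{prop:connectivity}, the space $|Y|$ is simply connected and $Y_p=|Y|^\wedge_p$ is $(2n+1)$-connected.

We claim that $Y_p\hq|J|\to B|J|$ has a section. The vertex $\omega$ of $|Y|$ is fixed by the constant simplicial subgroup $U(n)^\delta$ of $|J|$. Together with Lemma \ref{lem:JMO}, this gives maps
\[
T_p\to BU(n)^\delta\to Y_p\hq|J|\to B|J|
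\]
whose composite is a $p$-equivalence. By Theorem \ref{thm:BK}(1), the completed map $(Y_p\hq|J|)^\wedge_p\to(B|J|)^\wedge_p$ has a section up to homotopy. By Theorem \ref{thm:BK}(3) and (4), its homotopy fiber is $(Y_p)^\wedge_p\simeq Y_p$. The original fibration is therefore the homotopy pullback of the completed one, and the claim follows.

A section is the same as an equivariant map $E|J|\to Y_p$. Put
\[
\hY=\Map\Bigl(E|J|,\prod_pY_p\Bigr),
\]
with the action by conjugation. The sections for all primes define a fixed vertex. The constant maps give an equivariant weak equivalence $\prod_pY_p\to\hY$, and hence an equivariant map $|Y|\to\hY$. The space $\prod_{q\neq p}Y_q$ is simply connected and its homotopy groups are uniquely $p$-divisible, so its reduced $\FF_p$-homology vanishes. Thus $|Y|\to\hY$ is a $p$-equivalence for each $p$.
\end{proof}

\subsection{Spaces of sections}
For a submanifold $K\subset U$, let $\Gamma(K)$ be the simplicial set of sections over $|K|$ of the bundle
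\[
|\Fr(U)|\times_{|J|}\hY\to|U|.
\]
The pairing $(\phi,\Omega)\mapsto\phi^*\Omega$ assigns to each flat symplectic connection $\Omega$ on $\Delta^k\times U$ a $k$-simplex $s(\Omega)$ of $\Gamma(U)$. This assignment is equivariant for smooth families of symplectomorphisms of $U$. Let $s_0=s(\omega)$, and let $\Gamma_c(K)\subset\Gamma(K)$ consist of the sections which equal $s_0$ outside a compact subset of $K$. Taking $\Omega=\omega+dA$, we obtain the \textit{scanning map}
\[
s\colon|\cF(K)|\to\Gamma_c(K).
\]

For $K'$ open in $K$, we identify $\Gamma_c(K')$ with the space of sections over $K$ supported in a compact subset of $K'$. By excision, restriction is a weak equivalence between the two. We use the following standard properties of compactly supported sections of a fibration over a manifold. The functor $\Gamma_c$ commutes with increasing unions and takes isotopy equivalences to weak equivalences. For a closed submanifold $K\subset U$, the sequence
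\[
\Gamma_c(U\setminus K)\to\Gamma_c(U)\to\Gamma_c(K)
\]
is a fiber sequence. Finally, $\Gamma(K)$ and $\Gamma_c(K)$ are simply connected by obstruction theory, since $\hY$ is $(2n+1)$-connected.

\begin{theorem}\label{thm:scanning}
For every symplectic manifold $X$ of dimension $2n$ and every prime $p$, the scanning map $s\colon|\cF(X)|\to\Gamma_c(X)$ is a $p$-equivalence.
\end{theorem}

\begin{proof}
For an open set or a plaque $K$, let $\Phi(K)$ be the homotopy fiber of $|\cF(K)|^\wedge_p\to\Gamma_c(K)^\wedge_p$. It is connected. We call $K$ \textit{good} if $\Phi(K)$ is contractible, or equivalently if the scanning map of $K$ is a $p$-equivalence. The second description shows that goodness passes to increasing unions of open subsets.

Let $K$ be a plaque which is closed in $U$. By Proposition \ref{prop:restriction}, Remark \ref{rem:top}, and Theorem \ref{thm:BK}, the restriction sequences for $|\cF|$ and for $\Gamma_c$ both become fiber sequences after completion. Hence there is a fiber sequence
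\[
\Phi(U\setminus K)\to\Phi(U)\to\Phi(K).
\]
Consequently,
\begin{equation}\label{eq:good}
K\text{ is good}\iff\Phi(U\setminus K)\to\Phi(U)\text{ is a weak equivalence}.
\end{equation}

We prove by induction on $j$ that every plaque of dimension $j$ is good. We may work in $\RR^{2n}$. For $j=0$, this is Proposition \ref{prop:fixed}(1). Let $j\geq1$, and consider a closed cube $C=[0,c]^j$ in a coordinate subspace. We have inclusions
\[
\RR^{2n}\setminus C\ \subset\ \RR^{2n}\setminus\partial C\ \subset\ \RR^{2n}\setminus\{0\}.
\]
The middle set is obtained from the last one by removing open faces of dimension less than $j$, in order of increasing dimension. By \eqref{eq:good} and induction, the second inclusion induces a weak equivalence on $\Phi$. The first set is obtained from the last one by removing the sets $[0,c]^{i-1}\times(0,c]\times\{0\}$ for $i=1,\dots,j$. By Lemma \ref{lem:collapse}, the composite inclusion induces a $p$-equivalence on $\cF$. It is an isotopy equivalence, so it also induces a weak equivalence on $\Gamma_c$, and hence on $\Phi$. Therefore the first inclusion induces a weak equivalence on $\Phi$. By \eqref{eq:good}, the open cube $C\setminus\partial C$ is good.

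Next, let $K\subset\RR^j$ be the interior of a finite union of closed cubes of one grid. It is a finite disjoint union of open cubes of dimension at most $j$. Remove these from $U=K\times\RR^{2n-j}$ in order of increasing dimension. Each is closed in what remains, so $\Phi(U\setminus K)\to\Phi(U)$ is a weak equivalence, and $K$ is good. Every plaque of dimension $j$ is an increasing union of such sets. This completes the induction.

Finally, let $U\subset X$ be open and relatively compact. Cover it by finitely many closed $2n$-dimensional cubes, each in a Darboux chart of $X$. Take the cubes one at a time. For each cube, remove from the current open set its intersections with the open faces of the cube, in order of increasing dimension and ending with the interior. At each step we remove a plaque which is closed in the current set, and at the end nothing is left. By \eqref{eq:good}, we have $\Phi(U)\simeq\Phi(\emptyset)=\pt$. Since $X$ is an increasing union of such sets $U$, it is good.
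\end{proof}

\section{Characteristic classes of flat symplectic fibrations}\label{sec:proof}

Let $G$ be one of the groups (a), (b), and (c). We regard $G$ as the presheaf of smooth families, supported in a common compact set in case (a). By smooth approximation, $B|G|$ is a model of $BG$. Put
\[
\overline{B}G=|G|/G^\delta .
\]
Then $\overline BG\hq|G|\to B|G|$ is a model of $\iota$. A family $(g_t)$ of symplectomorphisms determines a flat symplectic connection, namely the pullback of $\omega$ under $(t,x)\mapsto g_t^{-1}(x)$. This connection is unchanged if the family is multiplied on the right by a constant. Applying $s$, we obtain a $|G|$-equivariant map
\[
s\colon\overline BG\to\Gamma_c(X).
\]
In case (c), the group $Q$ acts through $Q\to\Symp(X,\omega)$.

\begin{proposition}\label{prop:groups}
The map $s\colon\overline BG\to\Gamma_c(X)$ is a $p$-equivalence for every prime $p$.
\end{proposition}

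\begin{proof}
The space $\overline BG$ depends only on the identity component $G_0$. In case (a), consider the flux homomorphism
\[
|G_0|\to\Lambda\otimes_\RR H^1_c(X;\RR),\qquad (g_t)\mapsto\bigl(v\mapsto[\,i_{(\partial_vg_t)\circ g_t^{-1}}\,\omega\,]\bigr).
\]
It is a surjective homomorphism of simplicial groups, because $df\otimes[i_\xi\omega]$ is the image of the flow of $\xi$ at time $f(t)$. Let $S$ be the quotient of its kernel by $G_0^\delta$. We obtain a fiber bundle
\begin{equation}\label{eq:flux}
S\to\overline BG\to K(H^1_c(X;\RR),1).
\end{equation}

Parallel transport gives a map $|\cF(X)|\to S$. Conversely, let $\Omega$ be the connection of a $k$-simplex of $S$. Since its flux vanishes, a choice of Hamiltonians gives a horizontal form $A$, with compact support in $X$, such that $\Omega-\omega-dA$ has only $dt_i\wedge dt_j$ components. This form is closed, so it is pulled back from $\Delta^k$. If $X$ is not compact, it is zero and $A$ is unique. If $X$ is closed, we can absorb a primitive of it into $A$, and then $A$ is unique up to a closed one-form on $\Delta^k$. Hence $|\cF(X)|\to S$ is an isomorphism or a principal $\Lambda$-bundle. By Theorem \ref{thm:scanning}, the map $S\to\Gamma_c(X)$ is a $p$-equivalence.

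This map factors through $\overline BG$, so $H_*(S)\to H_*(\overline BG)$ is injective. It follows that the monodromy of \eqref{eq:flux} acts trivially on $H_*(S)$. Since the base has the homology of a point, $S\to\overline BG$ is a $p$-equivalence. This proves case (a).

In case (b), we have $\overline BG=S$, because smooth paths in $\Ham(X,\omega)$ are Hamiltonian isotopies \cite{Ban}. In case (c), the group $G_0$ is a central $S^1$-extension of $\Ham(X,\omega)$ \cite{Kos}. Thus $\overline BG\to S$ is a principal bundle with group $|S^1|/(S^1)^\delta=\Lambda$, and so it is a $p$-equivalence.
\end{proof}

\begin{lemma}\label{lem:section}
The fibration $\Gamma_c(X)\hq|G|\to B|G|$ has a section.
\end{lemma}

\begin{proof}
The fixed vertex of Proposition \ref{prop:fixed}(2) defines a constant equivariant map $|\Fr(X)|\to\hY$. This is a vertex $s_1\in\Gamma(X)$ fixed by $|G|$, which proves the lemma if $X$ is closed.

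In general, put $\Gamma_\infty=\colim_L\Gamma(X\setminus L)$, where $L$ runs over the compact subsets of $X$. The restriction $\Gamma(X)\to\Gamma_\infty$ is a Kan fibration whose fiber over $s_0$ is $\Gamma_c(X)$. It is $|G|$-invariant, since each simplex of $|G|$ has compact support. Hence
\[
\Gamma(X)\hq|G|\to B|G|\times\Gamma_\infty
\]
is a fibration, and it has a section over $B|G|\times\{s_1\}$. As $\Gamma(X)$ is connected, $s_0$ and $s_1$ are joined by a path. Lifting this path gives a section over $B|G|\times\{s_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B'$ be the homotopy pullback of
\[
BG^\delta\simeq\overline BG\hq|G|\xrightarrow{\ s\ }\Gamma_c(X)\hq|G|\longleftarrow B|G|,
\]
where the second map is the section of Lemma \ref{lem:section}. The projection $B'\to B|G|$ is homotopic to the composite $B'\to BG^\delta\to B|G|$. Its homotopy fiber is the homotopy fiber $F$ of $s\colon\overline BG\to\Gamma_c(X)$. By Proposition \ref{prop:groups}, this map is a $p$-equivalence, and its target is simply connected. The Serre spectral sequence therefore gives $\widetilde H_*(F;\FF_p)=0$ for every $p$. In particular, $F$ and $B'$ are connected.

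By the theorem of Kan and Thurston \cite{KT}, there are a discrete group $\Pi$ and a map $B\Pi\to B'$ whose homotopy fiber has the integral homology of a point. The composite $B\Pi\to B'\to BG^\delta$ is homotopic to $B\rho$ for a homomorphism $\rho\colon\Pi\to G$. The homotopy fiber of $B\Pi\to BG$ maps to $F$ with acyclic homotopy fibers, so it has the $\FF_p$-homology of a point for every $p$. The last assertion of the theorem follows from the Serre spectral sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:milnor}]
The splittings are given by $B\rho$ and the inverse of the isomorphism in Theorem \ref{thm:main}. If $\iota^*u=0$ for an integral class $u$, then the reduction of $u$ modulo $m$ is zero for every $m$. Thus $u$ is divisible by every $m$. If $H_{k-1}(BG;\ZZ)$ is finitely generated, then $H^k(BG;\ZZ)$ is the direct sum of a finite group and $\operatorname{Hom}(H_k(BG;\ZZ),\ZZ)$. Neither summand has a non-zero element divisible by every $m$.
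\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bordism}]
By Theorem \ref{thm:main}, the groups $H_*(BG,B\Pi;\ZZ)$ are $\QQ$-vector spaces. By the Atiyah--Hirzebruch spectral sequence, so are the oriented bordism groups of the pair $(BG,B\Pi)$. A bordism class of finite order in $BG$ therefore maps to zero in the relative group. Hence it comes from $B\Pi$, and so from $BG^\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
Choose classes $x_1,\dots,x_r\in H_k(BG;\ZZ)$ and an integer $N>0$ with $\langle u_i,x_j\rangle=N\delta_{ij}$. Let $\theta$ be the composite
\[
(\QQ/\ZZ)^r\to H_k(BG;\QQ/\ZZ)\cong H_k(B\Pi;\QQ/\ZZ)\to H_k(BG^\delta;\QQ/\ZZ),
\]
where the first map is $q\mapsto\sum x_j\otimes q_j$. Then $\langle\iota^*u_i,\theta(q)\rangle=Nq_i$. Let $\partial$ be the Bockstein homomorphism from the last group to $H_{k-1}(BG^\delta;\ZZ)$. If $\partial\theta(q)=0$, then $\theta(q)$ is the reduction of a rational class. Each $\iota^*u_i$ vanishes on rational classes, so $Nq=0$. Thus $\partial\theta$ has finite kernel, and its image is isomorphic to $(\QQ/\ZZ)^r$. This image is divisible, so it is a direct summand.
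\end{proof}

\section{Example}\label{sec:example}

We now apply Corollary \ref{cor:torsion} to manifolds on which no circle action is assumed.

\begin{theorem}\label{thm:example}
Let $(X,\omega)$ be a closed, one-connected, and integral symplectic manifold of dimension $2n\geq4$. Let $X_\varepsilon$ be its symplectic blow-up of weight $\varepsilon$ at a point. If $\varepsilon>0$ is rational and sufficiently small, then $H_{2k-1}(B\Symp(X_\varepsilon)^\delta;\ZZ)$ has a direct summand isomorphic to $\QQ/\ZZ$ for each $k$ with $2\leq k\leq n$.
\end{theorem}

Let $\pi\colon E\to B$ be a symplectic fibration whose fiber $(M,\omega_M)$ is closed, one-connected, and of dimension $2n$. Its \textit{coupling class} is the unique class $c\in H^2(E;\RR)$ which extends $[\omega_M]$ and satisfies $\pi_!(c^{n+1})=0$. We consider the characteristic classes
\[
\mu_k=\pi_!(c^{n+k})\in H^{2k}(B;\RR),
\]
which agree with Reznikov's classes up to a constant factor (see \cite{KeM,Rez}).

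\begin{lemma}\label{lem:mu}
The class $\mu_k$ vanishes in $H^{2k}(B\Symp(M)^\delta;\RR)$ for $k\geq1$. If $[\omega_M]$ is rational, then a non-zero multiple of $\mu_k$ comes from $H^{2k}(B\Symp(M);\ZZ)$.
\end{lemma}

\begin{proof}
A flat symplectic fibration over a manifold carries a closed extension $\Omega$ of $\omega_M$ with $\Omega^{n+1}=0$. Thus $c=[\Omega]$ and $\mu_k=0$. Since rational homology is spanned by manifolds, the first assertion follows.

Let $w\in H^2(M;\ZZ)$ be a positive multiple of $[\omega_M]$, and consider the integral Serre spectral sequence of the universal fibration. We have $d_2w=0$, and $w^{n+1}=0$ gives $(n+1)w^n\,d_3w=0$ in $E_3^{3,2n}\subset H^3(B\Symp(M);\ZZ)$. Hence $d_3w$, which is the negative of the Dixmier--Douady class of $w$, has finite order. A positive multiple of $w$ therefore extends to a class $a\in H^2(E;\ZZ)$. The integral class $(n+1)\pi_!(a^n)\,a-\pi^*\pi_!(a^{n+1})$ is a non-zero multiple of $c$, and the second assertion follows.
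\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Lemma \ref{lem:mu} and Corollary \ref{cor:torsion}, it is enough to find a symplectic fibration with fiber $X_\varepsilon$ and $\mu_k\neq0$. We use the family of blow-ups at all points of $X$ (cf.\ \cite{McD08}). Let $E$ be the blow-up of $X\times X$ along the diagonal, and let $\pi,q\colon E\to X$ be induced by the two projections. Let $e\in H^2(E;\ZZ)$ be dual to the exceptional divisor. For small $\varepsilon$, a $U(n)$-equivariant family of Darboux charts makes $\pi$ a symplectic fibration with fiber $X_\varepsilon$. The class $a=q^*[\omega]-\varepsilon e$ extends the symplectic class of the fibers.

On the exceptional divisor, $q$ and $\pi$ agree. We also have $\pi_!(e^i)=0$ for $0<i<n$, and $\pi_!((-e)^n)=-1$. Since $[\omega]^{n+l}=0$ for $l\geq1$, we obtain
\[
\pi_!(a^{n+l})=-\binom{n+l}{n}\varepsilon^n[\omega]^l+O(\varepsilon^{n+1})\qquad(l\geq1),
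\]
while $\pi_!(a^n)=\int_X\omega^n-\varepsilon^n$. Therefore $c=a+\pi^*b$ with $b=O(\varepsilon^n)$. For $k\geq2$, each term involving $b$ in the expansion of $\pi_!((a+\pi^*b)^{n+k})$ is $O(\varepsilon^{2n})$. Hence
\[
\mu_k=-\binom{n+k}{n}\varepsilon^n[\omega]^k+O(\varepsilon^{n+1}),
\]
which is non-zero for $2\leq k\leq n$ and small $\varepsilon$.
\end{proof}

\begin{remark}
If $X$ is a projective K3 surface, then $X_\varepsilon$ has no non-trivial symplectic circle action. Such an action would be Hamiltonian, and would force $X_\varepsilon$ to be rational or ruled \cite{Kar}. Thus the summand $\QQ/\ZZ$ of $H_3(B\Symp(X_\varepsilon)^\delta;\ZZ)$ does not come from an action of a compact connected Lie group.
\end{remark}

\end{document}
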